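\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\fg}{\mathsf{g}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{On Cayley graphs with Cantor spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the spectrum of a Cayley graph can be a Cantor set. This settles a question that goes back to the work of Bartholdi and Grigorchuk on Schreier graphs. Our examples are finitely presented: they are direct products of a Higman--Thompson group $V_d$ with a finite group.

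On the simple group $V_d$ itself we obtain a finitely supported symmetric random walk with Cantor spectrum. The gaps are opened by finite resonators, which are assembled by a reversible Turing machine encoded in the group ring.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ with a finite symmetric generating set $S$ determines the Markov operator $M=\frac1{|S|}\sum_{s\in S}s$ on $\ell^2(G)$, whose spectrum is called the spectrum of the Cayley graph. A basic problem is to decide what this compact set can look like. Among the shapes known for infinite groups are an interval, a union of two intervals~\cite{DG,GNP} and a union of any finite number of intervals~\cite{Har}. If weights on the generators are allowed, one also finds an interval together with a convergent sequence of points~\cite{GSi}. Schreier graphs behave quite differently. Bartholdi and Grigorchuk~\cite{BG} discovered that their spectra can be Cantor sets, and this has since been observed for many self-similar and spinal groups, see~\cite{GLN,GNP,Bas}. Whether the same can happen for a Cayley graph is asked in~\cite{DG,GNP,Har}. It is Problem~3 in the survey~\cite{GSa}, where it is stated to be open both for the uniform distribution on the generators and for anisotropic ones.

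In this paper we answer the question in both forms. A Cantor set is a nonempty compact set which is nowhere dense and has no isolated points. We write $V_d$ for the Higman--Thompson group of the $d$-regular rooted tree. For even $d$ it is finitely presented and simple~\cite{Hig}.

\begin{thm}\label{thm:cayley}
Let $d$ be a sufficiently large power of $2$. There is a finite group $Q$ such that $V_d\times Q$ has a Cayley graph whose spectrum is a Cantor set.
\end{thm}

The graph has no weights, loops or multiple edges. We obtain it from the following result.

\begin{thm}\label{thm:weighted}
Let $d$ be a sufficiently large power of $2$. There is a symmetric probability measure on $V_d$, with rational values and finite generating support, whose Markov operator on $\ell^2(V_d)$ has a Cantor set as its spectrum.
\end{thm}

Let us describe the proof. Elements of a group ring with coefficients of both signs can simulate Turing machines, as in the work of Grabowski~\cite{Gra} following Austin~\cite{Aus}. The difficulty is that a Markov operator has nonnegative coefficients. The machine must therefore be dominated by a positive operator $m_0$, which brings a spectrum of its own. We choose $m_0$ to be a direct sum of finite \emph{clusters}. This is the mechanism known for lamplighter groups~\cite{GZ,LNW}; that it can survive in a simple group is suggested by~\cite{LB}. The eigenvalues of the clusters may well be dense in intervals, and we make no attempt to compute them.

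Instead we use the principle of Schenker and Aizenman~\cite{SA}: attaching the same finite resonator to every vertex of a graph opens a gap at each resonance. There is no room in the group ring to attach infinitely many resonators to every vertex. Large clusters are rare, however, and the machine turns this rarity into memory. It uses the memory to attach to each large cluster copies of smaller ones. Any interval in the spectrum would contain an eigenvalue of one of these, and hence a gap. Finally, each finite piece of the resulting operator reappears elsewhere with a potential ranging over a thin perfect set that contains $0$. This excludes isolated points.

The generating sets we obtain are very large, and nonamenability is used in the proof. We do not determine the Lebesgue measure of the spectrum.

Section~\ref{sec:prelim} sets up a calculus of projections over $V_d$. In Section~\ref{sec:clock} we study an aperiodic clock, which drives the machines of Section~\ref{sec:machines}. The operator is defined in Section~\ref{sec:operator}. In Section~\ref{sec:finite} we decompose it into finite graphs and show that its spectrum is perfect, and in Section~\ref{sec:gaps} we show that the spectrum is nowhere dense. The two theorems are deduced in Section~\ref{sec:cayley}.

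\section{Preliminaries}\label{sec:prelim}

Let $d=2q+2$ be a large power of $2$ and let $X=\{0,1,x_1^\pm,\dots,x_q^\pm\}$. The $x_j^\pm$ are the \emph{lamp letters}. A \emph{cone} is a set $vX^\N$ with $v\in X^*$. We write $|Y|$ for the Lebesgue measure of a set of reals, and $Y_\delta$ for its closed $\delta$-neighborhood. The positive constants $c,C$ may change from line to line, and never depend on the running indices $n,k$. A constant is \emph{absolute} if it depends on none of our parameters.

\begin{dfn}(\textbf{Objects and morphisms})
A \emph{rearrangement} is a bijection between two finite disjoint unions of copies of $X^\N$ which cuts both into finitely many cones and matches these by replacing prefixes. The rearrangements of one copy form the group $V=V_d$.

A \emph{morphism} is a matrix of rational linear combinations of rearrangements. Morphisms have adjoints and can be composed. Placing them side by side defines a tensor product. An \emph{object} is a finite direct sum of morphisms which are projections, and objects are isomorphic if a morphism is a partial isometry from one onto the other. The coefficient of the identity defines a faithful trace $\tau$, multiplicative on tensor products.

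If the numbers of copies are congruent to $1$ modulo $d-1$, we may rearrange each union into a single copy. Morphisms then become matrices over $\Q[V]$ acting in the regular representation, and we identify an object with its range.
\end{dfn}

A \emph{pair} consists of two disjoint cones. If $y$ is their transposition, the projections $(1+y)/2$ and $(1-y)/2$ are the \emph{clean} and the \emph{dirty} pair. We shall often use that two families of equally many disjoint pairs, neither filling its space, are matched by a rearrangement whenever the numbers of copies are congruent modulo $d-1$.

\begin{dfn}(\textbf{Atoms and walls})
The \emph{lamps} at $v\in X^*$ are the $q$ transpositions of $vx_j^+X^\N$ with $vx_j^-X^\N$. The \emph{atom} $A$ is the projection onto the vectors fixed by the lamps at the empty word. The \emph{open atom} $O\le A$ is defined in the same way by the lamps at all words of length at most $1$, and $W=A-O$ is the \emph{wall}. Cutting $X^\N$ into $d$ cones gives an isometry
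\[
s:O\longrightarrow A^{\otimes d},
\]
the \emph{split}. It has nonnegative coefficients, and its range consists of the vectors symmetric in the factors $x_j^+,x_j^-$ for each $j$.
\end{dfn}

If we keep splitting open atoms, the final number of walls is the \emph{size} of the original atom. The total size of the $d$ factors is invariant under their permutations, so sizes define orthogonal projections in $A$. They add up to $A$. Indeed, their relative traces give the distribution of the number of leaves of a branching process with mean offspring $d\,2^{-qd}<1$.

Fix transpositions $y_1,\dots,y_r$ that generate Thompson's group $V_2$. Say $y_i$ exchanges the prefixes $u_i,u_i'\in\{0,1\}^*$, with $|u_i|\le|u_i'|$. Regarded as elements of $V$ they generate a group that maps onto $V_2$, and so is nonamenable. Let $t_i$ be the finite tree formed by the proper prefixes of $u_i,u_i'$ and their children. Let $N_i\le O$ be the average over the finite group generated by $y_i$ and the lamps at the vertices of $t_i$. Put $\Phi_i=A-N_i\ge W$. Since $\Phi_i\ge A(1-y_i)/2$, Kesten's criterion gives
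\begin{equation}\label{eq:flags}
\Phi_1+\dots+\Phi_r\ge cA.
\end{equation}

Let $L$ be the projection ``the first lamp pair at the empty word is dirty''. The next lemma says that $L$ is an infinite stack of \emph{cells}, each with a symbol and a content $R$.

\begin{lem}\label{lem:stack}
We have $L\cong\bigoplus_{\sigma\in X^q}R\otimes L$, for an object $R$ containing a copy of $A^{\otimes(d-1)}$.
\end{lem}
\begin{proof}
Cut both cones of a dirty pair $\Delta$ into $d$ subcones. Then $\Delta$ becomes the direct sum of all patterns of $d$ pairs in which an odd number are dirty. Identify $X$ with a group of order $d$. It acts freely by translations on its subsets of odd cardinality. Choosing in each orbit a subset that contains the neutral element, we get $\Delta\cong\bigoplus_{X}R_1\otimes\Delta$, where one summand of $R_1$ consists of $d-1$ clean pairs. Apply this $q$ times to the dirty pair of $L$, and cut $2(d-1)$ further cones off the remaining space. An atom consists of $q$ clean pairs and two cones, so the claim follows.
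\end{proof}

\begin{lem}\label{lem:wrap}
Any list of at most $d^{q/2}$ objects of the form $A^{\otimes(d-1)}\otimes\Phi_i$ embeds, with orthogonal ranges, into $L$, and the first letter of the top symbol can be prescribed. It also embeds into $W$, orthogonally to an object $B\le W$ isomorphic to the sum of two copies of $A^{\otimes(d-2)}\otimes L\otimes L$.
\end{lem}
\begin{proof}
List the transpositions $g_1,g_2,\dots$ defining $N_i$, beginning with the lamps at the leaves of $t_i$. Each normalizes the group generated by the previous ones. Hence $1-N_i$ is an orthogonal sum of projections dominated by the $(1-g_j)/2\cong L$, and $\Phi_i$ embeds in at most $d^3$ copies of $L$. The first claim now follows from Lemma~\ref{lem:stack} by using distinct symbols.

For the second, write only $q-1$ letters on the dirty pair, as in the proof of that lemma. At least $q$ clean pairs remain, also in the case of $B$. Move them to the lamp pairs at the empty word, and move the dirty pair to the first lamp pair at the word $0$.
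\end{proof}

\begin{dfn}(\textbf{Labels and packages})
The \emph{labels} are the projections $A$, $O$, $W$, $N_i$, $\Phi_i$, $B$, $\Pi$, the differences of nested ones among them, and $W-B-\Pi$. Here $B$ is the \emph{carrier} and $\Pi\le W$ is defined below. A \emph{flag} is a label contained in some $\Phi_i$.

A \emph{ticket} consists of the names of $d$ labels, the last being a flag, of three bits called \emph{last}, \emph{fork} and \emph{mark}, and of a \emph{message} of at most $C_1d$ bits. Here $C_1$ is a large absolute constant. If the bit \emph{last} is off, the last label must be $\Pi$. Apply Lemma~\ref{lem:wrap} with one object for each ticket, choosing $\Phi_i$ to contain its last label. The sum of the ranges in $W$ is the \emph{package} $\Pi$.

To \emph{unwrap} a layer of a package is to invert this embedding and to test each of the $d$ atoms against its label on the ticket. The layer is \emph{final} if the bit \emph{last} is on or a test fails. Otherwise the last atom is again a package. The \emph{history} of a wall says whether it is a carrier, a package or neither, and for a package lists the tickets and test results down to the final layer. A wall is \emph{marked} if it is a carrier, or if its final layer passes its tests, has the bit \emph{mark} on and has last label $B$.
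\end{dfn}

\section{Spectrum of the clock}\label{sec:clock}

A long path with constant weights would contribute an interval to the spectrum. All our long paths will instead be orbits of an aperiodic machine, a four-symbol variant of the machine SMART of Cassaigne, Ollinger and Torres-Avil\'es~\cite{COT}.

Use three bits of the first letter of each symbol as a \emph{digit} in $\{0,\dots,7\}$. The digit $0$ is \emph{blank} and $4,\dots,7$ are \emph{stops}. Let $\Omega$ be the sum of two copies of $L\otimes L$, indexed by states $\ff,\fg$. We picture a head standing between two stacks and facing the top of the second. It can \emph{turn}, exchanging the stacks, or \emph{cross} the cell it faces. The clock has the following rules.
\[
\begin{array}{ll@{\qquad}ll}
(\ff,0):&\text{write }1,\text{ turn},\ \ff; &(\fg,1):&\text{write }0,\text{ cross},\ \ff;\\
(\ff,\beta),\ \beta\ne0:&\text{turn},\ \fg; &(\fg,2):&\text{write }3,\text{ turn},\ \ff;\\
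(\fg,0):&\text{write }2,\text{ cross},\ \ff; &(\fg,3):&\text{write }0,\text{ turn},\ \fg.
\end{array}
\]
The new state and the digit behind the head determine the rule, so the rules define a partial isometry of $\Omega$. We give the rule $(\ff,1)$ weight $2$ and all others weight $1$. The \emph{clock operator} is the weighted partial isometry plus its adjoint.

Start in state $\ff$, with a digit $\alpha\neq0$ behind the head, and with $n$ blanks followed by $\beta\ne0$ ahead. By induction on $n$, the head crosses the blanks, turns at $\beta$, and comes back to face $\alpha$ in state $\fg$, with the tape restored. The word of weights is $e_n(\alpha,\beta)=f_n(\alpha)\,b_\beta\,g_n(\alpha)$. Here $b_\beta$ is the weight of $(\ff,\beta)$, the words $f_0,g_0$ are empty, and
\begin{equation}\label{eq:rec}
f_{n+1}(\alpha)=f_n(\alpha)\bullet e_n(1,\alpha)\,\bullet,\qquad
g_{n+1}(\alpha)=\bullet\, e_n(2,\alpha)\bullet e_n(3,\alpha)\bullet g_n(\alpha),
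\end{equation}
with $\bullet$ a step of weight $1$. This run visits $s_n=(8\cdot4^n-2)/3$ configurations. If $\alpha$ is a stop, it is a complete orbit, and we call it an \emph{excursion}.

With respect to the trace the digits are independent and uniform. Give each state mass $1$. Then the excursions have total mass $\sum_n\frac12\cdot\frac78\,8^{-n}s_n=2$, so they fill $\Omega$.

Let $\Lambda$ be the closure of the union of the spectra of all Jacobi matrices on $\Z$ which have zero diagonal and whose finite words of weights all occur in excursions. By~\eqref{eq:rec} the word of every excursion extends to such a matrix.

\begin{lem}\label{lem:thin}
There is $\gamma>0$ such that $|\Lambda_\delta|\le C\delta^\gamma$ for $0<\delta<1$.
\end{lem}
\begin{proof}
Let $E\in[-4,4]$. The transfer matrix
\[
T_t=\begin{pmatrix}1/t&0\\0&t\end{pmatrix}\begin{pmatrix}E&-1\\1&0\end{pmatrix},\qquad t=t_j,
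\]
sends $(\psi_j,t_{j-1}\psi_{j-1})$ to $(\psi_{j+1},t_j\psi_j)$. For a word $u$ let $T_u$ be the corresponding product. Let $Q_u=\sum_{0\le j<|u|}\psi_j^2$, a quadratic form in the initial vector, and put $D(u)=\sqrt{\det Q_u}$. Then $Q_{uv}=Q_u+T_u^tQ_vT_u$, and therefore
\[
D(uv)^2=D(u)^2+D(v)^2+2D(u)D(v)\cosh\varrho,
\]
where $\varrho$ is the hyperbolic distance between the two forms, normalized to have determinant $1$. In particular $D$ is superadditive.

Since $T_2T_1^{-1}=\mathrm{diag}(\frac12,2)$ moves every point of the hyperbolic plane by at least $2\log2$, one of the words $e_n(1,1),e_n(1,2)$ satisfies
\[
D(e_n)\ge D(f_n(1))+D(g_n(1))+c\min\{D(f_n(1)),D(g_n(1))\}.
\]
Both words occur in every $f_{n+3}$ and $g_{n+3}$. Let $\mu_n$ be the least of the numbers $D(f_n(\alpha))$ and $D(g_n(\alpha))/2$. Then~\eqref{eq:rec} gives $\mu_{n+3}\ge(64+c)\mu_n$, so $\mu_n\ge c(4a)^n$ for some $a>1$ and all $n\ge1$.

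Every sequence defining $\Lambda$ is a concatenation of words from a set $\mathcal W_n$ of bounded cardinality, namely the $f_n(\alpha)$ and $g_n(\alpha)$ followed by at most three letters. Put $Y=a^{n/4}$, and let $u,v\in\mathcal W_n$ and $e,e'$ be basis vectors. As $E$ increases, the direction of $T_ue$ turns monotonically with speed $Q_u(e)/\norm{T_ue}^2$, through a total angle of at most $\pi(|u|+1)$. As $\operatorname{tr}Q_u\ge2D(u)$, we get
\[
|\{E:\norm{T_u}\le Y\}|\le CY^2a^{-n}.
\]
Next let $m_-,m_+$ be the slopes of $T_ue$ and $T_v^{-1}e'$. Up to bounded factors, $m_-$ and $1/(m_+-m_-)$ are diagonal Green functions of finite Jacobi matrices. By Boole's identity each of them exceeds $z$ in modulus on a set of measure at most $C/z$. If the angle between the two lines is at most $Y^{-1/2}$, then one of the two functions exceeds $cY^{1/6}$ in modulus.

We have thus excluded $O(4^n)$ intervals of total length $O(a^{-n/24})$. For the remaining $E$, all $T_u$ have norm at least $Y$, and the most expanded image direction of each makes an angle at least $cY^{-1/2}$ with the most contracted direction of any other. For large $n$ the cone criterion shows that their products are uniformly hyperbolic, so $E\notin\Lambda$. Taking $\delta$ comparable to $8^{-n}$ finishes the proof.
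\end{proof}

If the digits are read and written modulo $4$, the rules define a unitary $U$ of $\Omega$. Let $\nu$ be the corresponding weighted self-adjoint operator and let $K=\spec(\nu)$. By Lemma~\ref{lem:wrap} we may let $\nu$ act on the carrier $B$.

\begin{lem}\label{lem:K}
The set $K$ is contained in $\Lambda$, has no isolated points, and contains $0$.
\end{lem}
\begin{proof}
A finite orbit segment of $U$ depends on finitely many digits, so it occurs in an excursion. Thus $U$ has no periodic configurations, and $\nu$ is a direct integral of stationary Jacobi matrices $J_\omega$ with spectra in $\Lambda$. Their eigenspaces have dimension at most $1$. By stationarity the spectral measure of $\nu$ with respect to $\tau$ has no atoms, so $K$ is perfect.

Suppose that $0\notin K$. Then all $J_\omega$ are invertible, and the entries of $J_\omega^{-1}$ are continuous in $\omega$. Exactly one of $J_\omega^{-1}(0,\pm1)$ is nonzero: if both were, the two odd halves of $J_\omega^{-1}\delta_0$ could be combined into a null vector. The side on which this happens is a continuous sign $\chi(\omega)$, and $\chi(U\omega)=-\chi(\omega)$ because $J_\omega^{-1}$ is symmetric. Now start in state $\ff$ with a nonzero digit behind and only blanks ahead. The configurations at times $|f_n|$ converge, while $|f_{n+1}|-|f_n|=s_n+1$ is odd. This is a contradiction.
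\end{proof}

Let $M$ be a Hermitian matrix of size $z$ and $P$ a projection. The eigenvalues of $M+\kappa P$ are Lipschitz in $\kappa$, so the two lemmas give
\begin{equation}\label{eq:thin}
|\spec(M\otimes1+P\otimes\nu)_\delta|\le Cz\delta^\gamma.
\end{equation}

\section{Machines in the group ring}\label{sec:machines}

Our aim in this section is to realize an infinite graph, given by an algorithm, inside a single morphism. Let $b\equiv1\pmod{d-1}$ be a further large parameter.

\begin{dfn}(\textbf{Programs})
A \emph{record} $x$ of \emph{level} $n\ge0$ is a string that assigns labels to $b+n(d-1)$ atoms, at least two of them flags. It may contain other data, and it has a \emph{type} from a bounded set. Let $[x]$ be the tensor product of its labels. A \emph{program} is a set of records with the following structure.

A \emph{step} from $x$ is an isometry of $[x]$ into a direct sum of objects $[x']$. It is composed of permutations of atoms, decompositions of labels into smaller ones, and at most one split or unwrapping, which leaves two flags untouched. It is a \emph{growth step} if it raises the level, and a \emph{level step} otherwise. At most one step leaves each record, and at most one arrives at it.

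A \emph{link} is an edge of weight $\pm1$ between records that differ only in their types. Links are prescribed by the types. Some types are \emph{tagged} and some are \emph{marked}; their first atom has label $B$. Steps preserve being tagged, and tagged steps do not touch this carrier.

We require that records can be stored, and records and steps recognized, with an absolutely bounded number of bits per atom. The algorithm may keep $d$ and $b$ in its finite control.
\end{dfn}

\begin{prop}\label{prop:machine}
Given a program, if $d$ and then $b$ are suitably large, there are an object $\CM$ and a self-adjoint morphism $H_\CM$ of $\CM$ with the following properties.
\begin{enumerate}[(a)]
\item $\CM$ is an orthogonal sum of countably many \emph{sites}, each with a level. Some sites are \emph{nodes}, and edges between nodes are links. The other sites form paths, each made of two consecutive excursions over $n+\mathrm{const}$ blanks in total, where $n$ is the level. These paths are attached to nodes only at their ends, and boundedly many to each node.
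\item There is a reducing subspace, the \emph{valid part}, consisting of the nodes $[x]$, the links, and a chain of sites for every step. Each edge of the chain is $1$ or $2$ times an isometry from a site to the sum of the next sites, and this isometry is unitary except at a split. The isometries compose to the step. The word of weights depends only on the level $n$ and on whether it is a growth step. Its length is between $2^{n/2}$ and $e^{C(n+1)}$.
\item In the valid part, the only diagonal term is $\nu$ acting on the carrier. It is present at marked records, and at the nodes and the first sites of the excursions of tagged records and steps.
\item The complement of the valid part is a direct sum of multiples of operators $M\otimes1+P\otimes\nu$, with $M$ a finite weighted graph and $P$ a projection. On each of them the level varies by at most $1$. Those of level at most $n$ have, up to isomorphism, at most $e^{C(n+1)}$ vertices in total.
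\item Identify $A^{\otimes b}$ with a projection in $\Q[V]$ by cutting $X^\N$ into $b$ cones. Then $\CM\oplus(\CM\otimes B\otimes A^{\otimes(d-2)})\oplus B$ embeds in its complement.
\end{enumerate}
\end{prop}
\begin{proof}
We first describe the hardware. A configuration consists of a finite control, two stacks, and a \emph{hand} of $h\equiv-1\pmod{d-1}$ atoms; we take $b$ to be about $3h$. The head cell has a stop digit. The blank cells on its two sides, up to the first nonblank ones, form together with it the \emph{tape}, whose length defines the level.

To represent $[x]$, put $h$ atoms in the hand and $d-1$ in each tape cell, with their labels written in the control and in the symbols. At each end of the tape let the rest of the stack be a \emph{cap}, made from $d-1$ atoms and a flag by Lemma~\ref{lem:wrap}, with top digit $1$ and with its labels recorded. A cell, cap or hand is \emph{proper} if it lies in the product of its stated labels. The type of $x$ is kept in the control and the rest of $x$ on the tape. A symbol holds about $\frac12\log_2d$ bits per atom, so for large $d$ there is room for any absolutely bounded number of tracks.

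A \emph{transition} is a partial isometry that changes the control and acts near the head. We realize it as a path. The path projects onto the domain of the transition, runs an excursion to one side of the head cell, crosses that cell, runs an excursion to the other side, crosses back, and applies the transition. Each transition has its own two copies of $\Omega\otimes A^{\otimes h}$, and the connecting edges have weight $1$. This gives (a).

We break each step into \emph{moves}. A move shifts the head, rewrites data, exchanges nearby labelled atoms, decomposes a label, or inserts a cell by a split or by inverting a package embedding. Moves are defined only when the pieces they involve are proper, and they produce proper pieces. The flag in a cap is exchanged only for another flag. The step writes the target record next to the source record and then erases the source, while counting its moves on the tape. Since the target determines the source, the intermediate configurations of different steps are distinct. Using full sweeps and idle moves, we make the number of moves and the positions of the head depend only on the level and the kind of step. The control names the moves that arrive at and leave a configuration. Call the configurations of records and the intermediate ones \emph{valid}. Validity is decidable in linear space, by trying all records and replaying their steps.

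Before and after every move we insert a \emph{guard}, which lets exactly the valid configurations through. By the theorem of Lange, McKenzie and Tapp~\cite{LMT}, a predicate decidable in linear space is decidable in linear space by a reversible Turing machine. The guard first checks that its scratch track is empty. It then runs through \emph{all} descriptions of a control and a tape of the current length. For each it computes validity, flips an output bit if the description is valid and agrees with the actual configuration (all pieces being proper), and undoes the computation. Finally it erases the output bit by a transition defined only if that bit is set. The motion of its head does not depend on the data. Links and diagonal terms are prescribed by the control, so we obtain (b) and (c).

A guard that can be traversed completely joins valid configurations. A component of the complement therefore consists of pieces of guards or unattached excursions, with at most one move or one group of linked nodes. A guard only moves the head, changes scratch symbols and reads commuting projections. The properness tests on the pieces involved in a move are constant on its domain and on its range. Hence the component is a finite scalar graph, and counting tape inscriptions gives (d).

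Finally, $\CM$ is a sum of at most $C(d)2^{O(h)}$ copies of $L\otimes L\otimes A^{\otimes h}$, with an absolute constant in the exponent. Pushing the hand onto a stack by Lemma~\ref{lem:stack} gives $d^{q\lfloor h/(d-1)\rfloor}$ orthogonal embeddings into an object with a dirty pair. For large $d$ and $h$ this is enough for the first two summands in (e), even if we reserve some top symbols for $B$. Move the dirty pair to a lamp pair of the first factor of $A^{\otimes b}$.
\end{proof}

\section{The operator}\label{sec:operator}

We now specify the program. \emph{Trunks} explore a cluster and carry the resonators, and \emph{probes} provide the entrance to a resonator. Building a resonator needs many flags, which a given trunk may fail to find. Different trunks thus carry different sets of earlier resonators, and this would shift their resonances. \emph{Replicas} remove the discrepancy by attaching all the possible trunks to each resonator at once.

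Let $n_{b-1}=b$, and for $k\ge b$ let $n_k$ be a tower of twos of height $n_{k-1}$. Define the $i$-length of $z\in\{0,1\}^*$ to be $|z|+|u_i'|-|u_i|$ if $z$ begins with $u_i$, and $|z|$ otherwise. Let $D_k^i$ be the set of words with fewer than $2n_{k-1}$ lamp letters whose maximal runs of letters $0,1$ all have $i$-length at most $2n_{k-1}$. It is a tree with fewer than $n_k$ vertices that contains all words of length at most $n_{k-1}$. A \emph{bud} is a word ending in a lamp letter. The tree $D_k^i$ is invariant under all lamps, and under $y_i$ applied in the cone of any bud.

\subsection*{Trunks} A starting record chooses an index $i$, a \emph{target} atom labelled $O$ or $W$, and two other atoms labelled $\Phi_{i_1},\Phi_{i_2}$. The remaining atoms are never used. They have label $A$, except that in a tagged trunk one of them is the carrier. Each step splits an open descendant of the target. It decomposes the new atoms as $W+O$, or as $W+(O-N_i)+N_i$ at buds, and records the outcome. The trunk halts when no open descendant is left.

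The steps between levels $n_{k-1}$ and $n_k$ form stage $k$; the first stage begins at level $0$. During stage $k$ the trunk first splits all open descendants with address in $D_k^i$, in a fixed order. The stage is \emph{successful} if at that moment at least $k$ descendants are flags. Afterwards it splits descendants that are not flags whenever it can. A successful stage then ends with at least $k$ flags, since if all descendants are flags there are more than $k$ of them. A trunk that reaches level $n_k$ in a successful stage \emph{forks}, and its record $x$ is called a \emph{master}.

\subsection*{Forks and hubs} All records of trunks, replicas and hubs come in two copies, which we regard as real and imaginary parts. This lets us use links of weight $\sqrt{-1}$. A \emph{triangle} consists of three records joined by links of weights $1,1,\sqrt{-1}$. At a fork the record is replaced by a triangle. One corner receives the incoming step, one starts the next growth step, and one starts a level step to the \emph{hub} of $x$.

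The hub is a fixed tree of triangles, depending only on $k$, joined by level steps and carrying the object $[x]$ throughout. It has one free corner for each $\theta=(\theta_j)_{b\le j<k}\in\{0,1\}^{k-b}$, and one more called the \emph{junction}. The master enters at the corner that lists its own earlier forks.

\subsection*{Replicas} A starting record has any labels that include a designated package and two other flags, and it may be tagged. Each step unwraps a layer and records the outcome. Suppose that at level $n_k$ the layer is not final, its fork bit is on, all messages so far are empty, and there are at least $k$ flags apart from the carrier of the tag. Then the replica forks as a master.

For a master $x$ of level $n_k$ and a corner $\theta$ other than its own, we single out the following run of a replica. Order the atoms of $x$, putting first the carrier if $x$ is tagged, then $k-1$ flags, and putting another flag last. The first $b-1$ atoms appear in the starting record, and the others in $n_k$ layers, with their labels. The fork bits prescribe $\theta$. The messages are empty in the first half of the layers and spell $x$ in the second half. A master contains no messages, so $C_1$ can be chosen large enough for this.

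At its final layer this run has a triangle joined to the corner $\theta$ of the hub of $x$. It then repeats the growth steps by which $x$ continues, until they halt or reach level $n_{k+1}-1$. Every other replica halts at its final layer.

\subsection*{Probes} A starting record has its first two atoms in $\Phi_{i_1},\Phi_{i_2}$, and records which atoms are walls. The probe splits open atoms, preferring those that are not flags, until only walls remain. We call its record at this moment a \emph{survey}. It then unwraps every package down to its final layer, and makes one level step to an \emph{end}. If exactly one wall of the survey is marked, the end is marked, with the corresponding carrier as its first atom.

Fix a sequence of surveys $\sigma_k$ in which all walls are packages, such that $\sigma_k$ has $w_k\le k$ walls and each such survey occurs infinitely often. For instance, read $\sigma_k$ from the digits of $k$. For a master $x$ of level $n_k$, distribute its atoms evenly among $w_k$ unmarked packages, each built around one of its flags. Let the messages spell the number of the package and then, across all packages, $x$. Consider the probe run that passes through $\sigma_k$ and finds precisely these packages in their order. Its last step restores the atoms and the data of $x$, and its end, the \emph{port}, is linked to the junction of the hub of $x$.

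\medskip
Each record lists boundedly many outcomes per atom. The records can be checked by replaying the rules, so this is a program and Proposition~\ref{prop:machine} applies. On
\[
A^{\otimes b}\oplus\CM\oplus(\CM\otimes B\otimes A^{\otimes(d-2)})\oplus B
\]
define $H_1$ as follows. On $\CM$ it is $H_\CM$. The \emph{main space} $A^{\otimes b}$ is coupled to $[x]\le A^{\otimes b}$ by the orthogonal projection, for every starting record $x$ of a probe or of the real copy of an untagged trunk. On the third summand, the \emph{spare copy}, take $H_\CM$ without its diagonal terms, and add $\nu$ on the new carrier at all nodes and all first sites of excursions. On the last summand take $\nu$. By (e), we regard $H_1$ as an element of $\Q[V]$.

Every $g\in V$ cuts our $b$ cones into smaller ones, permutes them and merges them again. Replacing each cut by the split $s$ and each merger by $s^*$ gives a morphism $m_g$ of the main space. It has nonnegative coefficients, has $g$ in its support, and preserves the total size. Let $m_0$ be a large integer multiple of $\sum(m_g+m_g^*)$, the sum running over a finite generating set that contains the support of $H_1$. Then
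\[
H=m_0+H_1\in\Q[V]
\]
is symmetric and nonnegative, and its support generates $V$. Put $\Sigma=\spec(H)$. The unused part of $\ell^2(V)$ contributes only the point $0\in K\subset\Sigma$.

The next lemma shows that the future of a trunk is described by commuting projections.

\begin{lem}\label{lem:future}
Each trunk object $[x]$ decomposes orthogonally according to the halting level $N$ and the list $\theta=(\theta_k)_{n_k\le N}$ of forks, and the steps intertwine these decompositions.

Let $k$ be large and $n\ge n_k$. For a starting record $x$ let $e_x\le[x]$ be the projection ``$N\ge n$ and $\theta_k=1$''. On the part of the main space of size greater than $b(1+n(d-1))$ we have $\sum_xe_x\ge c$, where $x$ runs over the trunks coupled to the main space.
\end{lem}
\begin{proof}
The level $N$ is determined by the size of the target. Define operators $F_v$ on $A$ by
\[
F_v=W+s^*\Big(\sum_{z\in X}F_{vz}\Big)s\qquad(v\in D_k^i),
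\]
where $F_{vz}$ acts on the factor $z$. For $v\notin D_k^i$ put $F_v=\Phi_i$ if $v$ is a bud, and $F_v=W$ otherwise. By invariance under the lamps, the sum preserves the range of $s$. So $F_v$ has integer spectrum, and it counts the flags that stage $k$ will find below $v$. It commutes with $O$ and with the size. If $v$ is a bud it commutes with $N_i$ as well, because $D_k^i$ is invariant under $y_i$ at $v$. By downward induction on $v$, the operators belonging to different stages commute. Summing over the current descendants of the target gives the first claim.

For the second, some atom of the main space has size greater than $1+n(d-1)$. By~\eqref{eq:flags}, applied to the two initial flags, it suffices to show that on such an atom the $r$ projections ``stage $k$ is successful for the index $i$'' have sum at least $c$. Split the atom as far as possible within $\bigcap_iD_k^i$, and consider one resulting tree.

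If this tree has at least $k$ walls, all indices succeed. Otherwise it has depth at least $k$, and some vertex of depth $k$ has no wall at or below it. Following lamp letters from this vertex, we find $z\ge2^{2n_{k-1}-k}$ buds that lie just outside every $D_k^i$. Let $Y_i\le z$ be the sum of the projections $\Phi_i$ at these buds. Then $\sum_iY_i\ge cz$ by~\eqref{eq:flags}, and so $\sum_i\mathbf 1(Y_i\ge k)\ge c-rk/z\ge c/2$.
\end{proof}

\section{Spectra of the finite components}\label{sec:finite}

We define two families of finite matrices by simultaneous induction.

The \emph{tree} $T(\theta,N)$ consists of the path of growth steps from level $0$ to level $N$, with \emph{origin} $o$, and the following attachments. If $\theta_k=1$, there is a triangle at level $n_k$, joined to the corner $(\theta_j)_{j<k}$ of a hub. Each other corner $\theta'$ of this hub is joined in the same way to a path from level $0$ to level $\min\{N,n_{k+1}-1\}$, which carries the earlier hubs prescribed by $\theta'$. The junction is linked to the port of the \emph{resonator} $Z_k=Z(w_k,n_k)$.

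To define the \emph{cluster} $Z(w,N)$, split all atoms of the main space, of the starting records and of the probes until only walls remain. This identifies their parts of size $w$ with subobjects of sums of copies of $W^{\otimes w}$. The operator $m_0$, the couplings, the projections of Lemma~\ref{lem:future} and the steps of the probes up to the surveys become matrices over $\Q[\Sym(w)]$. Take these in the regular representation of $\Sym(w)$. To the part of each trunk start with a given future attach the corresponding tree. Continue each survey by a path of growth steps up to level $N$ and one level step. We also allow $N=\infty$. The port of $Z_k$ is the end of the path that begins at $\sigma_k$ with the identity ordering of the walls.

Since $w_k\le k$ and $n_k$ grows so fast, induction shows that $T(\theta,N)$ has size at most $e^{C(N+1)}$.

\begin{prop}\label{prop:decomp}
The operator $H$ is a direct sum of multiples of operators $M\otimes1+P\otimes\nu$, possibly with $P=0$, where the finite matrix $M$ is
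\begin{enumerate}[(i)]
\item a tree, possibly with everything before some site of its main path deleted;
\item a cluster; or
\item a graph from Proposition~\ref{prop:machine}(d), a component of the spare copy, or a single vertex.
\end{enumerate}
Every tree that occurs, alone or attached to a cluster, also occurs tagged. Every cluster that occurs, alone or as a resonator, also occurs with $P$ the projection onto the ends of its probes.
\end{prop}
\begin{proof}
Sizes are finite almost everywhere with respect to $\tau$. So are histories: a package with $j$ nonfinal layers is mapped isometrically by a replica to level $j$, and the traces of the levels are summable.

Decompose the trunks by Lemma~\ref{lem:future}, and the replicas according to the histories of their packages. Each site is the orthogonal sum of the image of the preceding site and a complement, which is nonzero only after a split. Take the part of a starting record or of such a complement with a given future, and transport it forward. At a hub transport it also along the replicas, backward by the inverses of the unwrappings and forward by the continuation of the master. All these maps are isometries with orthogonal ranges. Apart from the resonators, the result is a scalar tree tensored with the subspace we began with.

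Next fix the size $w$ and the unordered list of histories of the walls. The group $\Sym(w)$ acts on the corresponding subobject of $W^{\otimes w}$ by a multiple of its regular representation, because nontrivial permutations have trace zero there. We thus get a multiple of a cluster. Its ends are all marked or all unmarked, and in the first case $\nu$ acts on one and the same carrier. The histories also determine whether it has a port. If it does, they determine the master, and since the packages are numbered the port is unique. So the cluster is the resonator of exactly one hub.

It remains to exclude infinite components. From a cluster or a replica pass to the hub to which it belongs, if any, then to the master of that hub and to the cluster of that master, and so on. The indices of the hubs met in this way increase. The part of a component that a hub of index $k$ separates from its master has at most $C_me^{Ck^2}$ vertices of level at most $m$, where the main space has level $0$. By Proposition~\ref{prop:machine}(b), the masters of level $n_k$ have total trace at most $C2^{-n_k/2}$. The product of these bounds is summable in $k$, so infinite chains of hubs have trace zero. Components of the spare copy are obtained from the same graphs by deleting the main space.

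For the last claims, replace an unused atom of a trunk by a carrier, or choose a tagged replica with the same forks and number of layers. Similarly, choose walls with the same total number of layers and exactly one mark.
\end{proof}

We note a unique continuation property. The forward edges of a probe are injective, and $\sum\Phi_{i_1}\otimes\Phi_{i_2}\ge c$ by~\eqref{eq:flags}. Solving the eigenvalue equation backward gives:
\begin{equation}\label{eq:uc}
\parbox{0.8\textwidth}{an eigenvector of a cluster that vanishes at all its ends vanishes on its probes and on its main space.}
\end{equation}

\begin{prop}\label{prop:perfect}
The set $\Sigma$ has no isolated points.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:decomp}, $\Sigma$ is the closure of the set of eigenvalues of the matrices $M+\kappa P$, $\kappa\in K$. Let $\lambda$ be such an eigenvalue, with eigenvector $\psi$. If $P\psi\ne0$, some analytic eigenvalue branch through $\lambda$ has nonzero derivative in $\kappa$. As $K$ is perfect, $\lambda$ is then not isolated. If $P\psi=0$, then $\psi$ is an eigenvector of $M$. It therefore suffices to treat the eigenvalues of $M$. Since $0\in K$, we may use any $P$ with which $M$ occurs.

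A graph of kind (iii) occurs in the spare copy, or is a vertex with $P=1$. There $P\psi\neq0$, because an eigenvector vanishing at the nodes and at the first sites of the excursions is zero.

For trees and clusters we use induction on the size of $M$. If $M$ is a tree, take its tagged version. Either $P\psi\ne0$, or $\psi$ vanishes outside the resonators, and then $\lambda$ is an eigenvalue of one of them. If $M$ is a cluster, take its marked version. By~\eqref{eq:uc}, either $P\psi\ne0$ or $\lambda$ is an eigenvalue of an attached tree.
\end{proof}

\section{Gaps in the spectrum}\label{sec:gaps}

This section is devoted to the proof that $\Sigma$ is nowhere dense. We first cut off the high levels, then find a resonator with an eigenvalue in a given interval, and finally show that it opens a gap.

Let $H^{(n)}$ be obtained from $H$ by deleting all steps that lead above level $n$, and everything above that level. We keep whole the graphs of Proposition~\ref{prop:machine}(d) that meet a level at most $n$. Call a component of $H^{(n)}$ \emph{large} if it is a truncated cluster with $w>b(1+n(d-1))$, and \emph{small} otherwise. The probes of a large component are all cut before their surveys, so it has no port and no diagonal term. Up to isomorphism, the small components have total size at most $e^{Cn^2}$.

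A \emph{wire} is a path of consecutive growth steps, possibly followed by a level step, with its first site removed.

\begin{lem}\label{lem:cut}
Let $J$ be a compact interval disjoint from $\Lambda$, and let $\delta=\exp(-2^{n/2})$. For large $n$ there is a closed set $\Theta_n$ with $|\Theta_n|\le\exp(-2^{n/3})$ and the following properties.
\begin{enumerate}[(a)]
\item It contains the $\delta$-neighborhoods of the spectra of the small components, and of all trees, their final segments and wires of level at most $n$.
\item Let $E\in J\setminus\Theta_n$, let $H'$ be $H$, $H^{(n)}$ or a wire, and let $\psi^+$ be the part of a vector $\psi$ at levels at least $n-2$. Then
\[
\norm{\psi^+}\le\delta^{-2}\norm{(H'-E)\psi}+\delta^9\norm\psi.
\]
\item Every point of $(\Sigma\cap J)\setminus\Theta_n$ is within $C\delta^9$ of an eigenvalue of a large component.
\end{enumerate}
\end{lem}
\begin{proof}
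Put $m=\lfloor n/3\rfloor$. Call a site \emph{deep} if it lies in an excursion over at least $m$ blanks, at distance at least $4^{m-1}$ from both ends. Extend the excursion to a Jacobi matrix on $\Z$ with spectrum in $\Lambda$. By the Combes--Thomas estimate, its resolvent at $E$ is bounded and decays exponentially, uniformly for $E\in J$. Hence
\[
\norm{\psi_{\mathrm{deep}}}\le C\norm{(H'-E)\psi}+Ce^{-c4^m}\norm\psi.
\]

Delete the deep sites. At levels at least $n-3$, one of the two excursions of each transition contains deep sites. So these levels fall into pieces, each with at most one group of linked nodes and boundedly many short excursions and stubs. By~\eqref{eq:rec} the stubs are prefixes of $f_m$ and suffixes of $g_m$. The pieces are thus of the form $M\otimes1+P\otimes\nu$, with polynomially many possible $M$, each of size at most $C4^m$.

Let $\Theta_n$ be the $\delta$-neighborhood of their spectra and of those in (a). By~\eqref{eq:thin}, $|\Theta_n|\le e^{Cn^2}\delta^\gamma$. Outside $\Theta_n$ the pieces have resolvents of norm at most $\delta^{-1}$, and $e^{-c4^m}$ is smaller than any fixed power of $\delta$. This gives (b). To get (c), subtract $\psi^+$ from an approximate eigenvector of $H$. The result is an approximate eigenvector of $H^{(n)}$ with error $C\delta^9$.
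\end{proof}

Let $\Gamma$ be the closure of the union of the spectra of all wires. By (a) and (b), every eigenvalue of a wire in $J$ lies in $\Theta_n$ for all large $n$. Thus $\Lambda\cup\Gamma$ is a closed set of measure zero.

From now on we assume, aiming at a contradiction, that $\Sigma$ contains an interval. It then contains a compact interval $J$ disjoint from $\Lambda\cup\Gamma$.

\begin{lem}\label{lem:resonance}
There is a point $\lambda$ in the interior of $J$ such that, along an infinite set of indices $k$, the resonator $Z_k$ has an eigenvalue $\lambda_k\to\lambda$ with an eigenvector not vanishing at the port. The values at the port of all unit eigenvectors for $\lambda_k$ tend to $0$.
\end{lem}
\begin{proof}
Take $n$ large and $E\notin\Theta_n$ in the middle third of $J$. By Lemma~\ref{lem:cut}(c), some large component has a unit eigenvector $\psi$ with eigenvalue within $C\delta^9$ of $E$. Removing its main space leaves trees and paths, so by (a) the main part of $\psi$ has norm at least $c\delta$. By (b), $\psi-\psi^+$ is an approximate eigenvector of some $Z(w,\infty)$, with error $C\delta^7$. The spectral subspace of $Z(w,\infty)$ for $[E-\delta,E+\delta]$ is therefore not orthogonal to the main space.

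Now $Z(w,\infty)$ is a finite matrix with finitely many infinite wires attached at the surveys. Their spectra lie in $\Gamma$, so its spectrum in $J$ is finite. We get an eigenvalue $\lambda$ whose eigenvector is nonzero on the main space. It is nonzero at some survey $\sigma$, since otherwise it would vanish on the wires and then, as in~\eqref{eq:uc}, on the main space. By symmetry we may assume that the walls at $\sigma$ have the identity ordering.

As $N\to\infty$, the Green functions of the finite wires at their first sites converge uniformly near $J$ to those of the infinite ones. Taking Schur complements, the Green function of $Z(w,N)$ at $\sigma$ converges to a meromorphic function with a pole at $\lambda$. So it has poles converging to $\lambda$. Take $N=n_k$ with $\sigma_k=\sigma$. The value of an eigenvector at the port is its value at $\sigma$ times the corner entry of the resolvent of the wire. This entry is nonzero, and tends to $0$ by the Combes--Thomas estimate.
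\end{proof}

Fix a large $k$ given by the lemma and put $n=n_{k+1}-1$. Call a quantity \emph{moderate} if it is bounded by a fixed iterate of the exponential function evaluated at $n_k$. For large $k$, moderate quantities are smaller than $\log n$.

A tree $T(\theta,N)$ with $N\le n$ becomes a union of wires after the removal of a moderate number of vertices. By interlacing, it has a moderate number of eigenvalues in $J$. Moreover, thanks to the replicas, all the trees $T(\theta,n)$ with $\theta_k=1$ are \emph{the same} Hermitian matrix $Y$. They differ only in the choice of the origin $o_\theta$.

\begin{lem}\label{lem:residue}
The matrix $Y$ has a unit eigenvector $\psi$, with eigenvalue $E_*$ tending to $\lambda$ as $k\to\infty$, such that $1/|\psi(o_\theta)|$ is moderate for every $\theta$.
\end{lem}
\begin{proof}
Let $p$ be the port of $Z_k$ in $Y$, and $p'$ the adjacent junction. Let $\varphi$ be the normalized projection of $\delta_p$ onto the $\lambda_k$-eigenspace of $Z_k$. Then $(Y-\lambda_k)\varphi=\varphi(p)\delta_{p'}$ tends to $0$. Since $Y$ has a moderate number of eigenvalues in $J$, it has a unit eigenvector $\psi$ with eigenvalue $E_*$ close to $\lambda_k$ and with $1/|\langle\psi,\varphi\rangle|$ moderate.

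The matrix $Z_k$ has moderate size and rational entries of moderate height. Its eigenvalues and $\varphi(p)$ are thus algebraic numbers of moderate degree and height. By Liouville's inequality and Lagrange interpolation, $\varphi=f(Z_k)\delta_p$ for a polynomial $f$ with moderate degree and coefficients. The restriction of $\psi$ to $Z_k$ satisfies $(Z_k-E_*)\psi=-\psi(p')\delta_p$. It follows that $|\langle\psi,\varphi\rangle|$ is at most a moderate multiple of $|\psi(p)|+|\psi(p')|$.

The path from $o_\theta$ to $p$ has moderate length, and $o_\theta$ has only one neighbor. It remains to show that along this path each value of $\psi$ is bounded by a constant times the preceding ones. At a vertex of degree $2$ this is the eigenvalue equation. Suppose that the path enters a triangle $u,v,z$ at $u$, and that the values so far are at most $t$ in modulus. The equation at $u$ gives
\[
Y_{uv}\psi(v)+Y_{uz}\psi(z)=O(t).
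\]
Sum $\overline\psi\,(Y-E_*)\psi=0$ over $z$ and the finite part of $Y$ hanging from it, and take imaginary parts. This gives
\[
\operatorname{Im}\,\overline{\psi(z)}\big(Y_{zu}\psi(u)+Y_{zv}\psi(v)\big)=0.
\]
Eliminate $\psi(v)$. Since $Y_{zv}Y_{vu}Y_{uz}=\pm\sqrt{-1}$, we obtain $|\psi(z)|^2\le Ct|\psi(z)|$. Hence both $\psi(z)$ and $\psi(v)$ are $O(t)$.
\end{proof}

\begin{prop}\label{prop:nowhere}
The set $\Sigma$ is nowhere dense.
\end{prop}
\begin{proof}
We keep the assumption and notation above. Let
\[
G_{\theta,N}(E)=\langle(E-T(\theta,N))^{-1}\delta_o,\delta_o\rangle,\qquad N\le n.
\]
Each of these functions is a sum of terms $a_j/(E-E_j)$ with $a_j\ge0$ and $\sum a_j=1$. By Lemma~\ref{lem:residue}, those with $N=n$ and $\theta_k=1$ have a common pole $E_*$ with residues at least $a$, where $1/a$ is moderate.

Let $\rho$ be a sufficiently small constant times $a$. Altogether the trees have at most $n$ times a moderate number of eigenvalues in $J$. So one of the intervals $(E_*+\rho^{j+1},E_*+\rho^j]$, with $j\ge1$ of at most this order, contains none of them. Put $\eta=2\rho^{j+1}$ and $I=[E_*+\eta,E_*+2\eta]\subset J$. Then $\eta\ge e^{-n^2}$. For $E\in I$, the poles to the left contribute positively, and those to the right are at distance at least $c\eta/\rho$. Therefore
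\[
G_{\theta,N}(E)\ge-\frac{C\rho}\eta\quad\text{always},\qquad
G_{\theta,n}(E)\ge\frac a{2\eta}-\frac{C\rho}\eta\quad\text{if }\theta_k=1.
\]

Consider a large component of $H^{(n)}$. Its trunks are sums of trees $T(\theta,N)$. The part of each probe generated by its starting record is a multiple of the path $T(0,n)$, and the rest of the probe is a sum of final segments of that path, decoupled from the main space. Leave these segments aside. By Lemma~\ref{lem:future}, the Schur complement of $E-H^{(n)}$ on the main space of the component is at most
\[
E-m_0-\frac a{2\eta}\sum_xe_x+\frac{C\rho}\eta\ \le\ C-\frac{ca-C\rho}\eta\ <\ 0.
\]
Thus the only eigenvalues of large components in $I$ are those of the decoupled segments, whose $\delta$-neighborhoods lie in $\Theta_n$. By Lemma~\ref{lem:cut}(c), the middle third of $I\subset\Sigma$ is contained in $\Theta_n$. This is impossible, because $e^{-n^2}/3>\exp(-2^{n/3})$ for large $n$.
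\end{proof}

\section{Spectra of Cayley graphs}\label{sec:cayley}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By Propositions~\ref{prop:perfect} and~\ref{prop:nowhere}, $\Sigma$ is a Cantor set. Divide $H$ by the sum of its coefficients.
\end{proof}

It remains to remove the weights without creating intervals or isolated points.

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Rescale so that $H=\sum_{g\in S_0}a_gg$ with positive even integers $a_g$. Recall that $0\in\Sigma$. Choose an elementary abelian $2$-group $F$ of order $D\ge\max a_g$, and an element $z\neq 0$ of $F$. Choose subsets $F_g=F_{g^{-1}}\subset F$ of cardinality $a_g$, invariant under translation by $z$.

Let $Q_1=F^{S_0\sqcup\{*\}}$, and let an involution $\sigma$ act on it by exchanging the coordinates $g$ and $g^{-1}$. Let $e_1,\dots,e_D$ be the standard basis of $(\Z/2\Z)^D$. In $V\times(Q_1\rtimes\langle\sigma\rangle)\times(\Z/2\Z)^D$ consider the symmetric set
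\[
S=\{(g,x\sigma,0):g\in S_0,\ x_g\in F_g\}\ \cup\ \{(1,x,e_j):x_*=0,\ 1\le j\le D\},
\]
which does not contain the identity. We decompose $\frac D{|Q_1|}\sum_{s\in S}s$ according to the $\sigma$-orbits of the characters $\chi$ of $Q_1$. Write $\Xi=\{-D,-D+2,\dots,D\}$ for the spectrum of $\sum_je_j$.
\begin{itemize}
\item For trivial $\chi$ we get $H\sigma+\sum_je_j$, with spectrum $(\Sigma\cup-\Sigma)+\Xi$.
\item If $\chi$ is nontrivial only in the coordinate $g$, we get a self-adjoint unitary multiplied by $\sum_{x\in F_g}\chi(x)$. This number lies in $\Xi$.
\item If $\chi$ is nontrivial only in the coordinate $*$, we get $\sum_je_j$.
\item In all other cases we get $0$.
\end{itemize}
Since $0\in\Sigma$, the whole spectrum is $(\Sigma\cup-\Sigma)+\Xi$. It is a finite union of Cantor sets, and hence a Cantor set.

The spectrum is unchanged if we pass to the subgroup generated by $S$. This subgroup maps onto $V$, so it has finite index. As $V$ is infinite and simple, the subgroup contains $V$, and so it equals $V\times Q$ for a finite group $Q$.
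\end{proof}

\end{document}
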